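# Sharp exponents for forbidden distances and forbidden intersections

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $m(n,t)$ be the largest size of a family of subsets of an $n$-element set in which no two members have exactly $t$ common elements. Erdős asked for this function, and Frankl and Rödl proved that it is exponentially smaller than $2^n$ when $t/n$ lies in a closed subinterval of $(0,1/2)$. We determine its growth rate: for every $t\le n/2$,
$$m(n,t)=2^{o(n)}\max\left\{\binom nt,\ \binom n{\lfloor (n+t)/2\rfloor}\right\}.$$

We also determine the growth rates of the independence and chromatic numbers of the Hamming cube with any forbidden even distance $D\ge 3n/7$. The case $D=n/2$ proves Frankl's conjecture on the orthogonality graph up to a factor $2^{o(n)}$, in every dimension divisible by four. Finally, with the same loss, we remove the prime-power hypothesis from the Frankl–Wilson theorem whenever the forbidden intersection is at most that of two random sets.

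The proofs are elementary and do not use the polynomial method.

## 1 Introduction

Erdős asked for the exponential growth rate of the chromatic number $\chi(\mathbb R^d)$ of the unit-distance graph. Davies [4] recently proved that
$$(2+o(1))^d\le\chi(\mathbb R^d)\le\left(\tfrac{3\sqrt3}{2}+o(1)\right)^d .$$
Earlier exponential lower bounds came from distance graphs on the Hamming cube and on similar sets of integer vectors. They relied on the method of Frankl and Wilson [10], which requires a certain parameter to be a prime power.

Davies's lower bound needs no such hypothesis. It rests on the fact that a measurable set avoiding one distance can, at negligible cost, be made to avoid an interval of distances. In the cube this fails, since a code can skip a distance for reasons of divisibility. To our knowledge, the growth rates of the corresponding discrete problems have remained unknown outside special arithmetic cases. We determine several of them.

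Throughout, $H(p)=-p\log p-(1-p)\log(1-p)$, logarithms are to base $2$, and all $o(\cdot)$ terms are uniform in the parameters other than $n$.

The oldest of these problems is due to Erdős [6]. Let $m(n,t)$ be the largest size of a family of subsets of $[n]$ in which no two members meet in exactly $t$ elements. There are two obvious constructions: all sets of size less than $t$, and all sets of size more than $(n+t)/2$. Frankl and Füredi [8] determined $m(n,t)$ for fixed $t$ and large $n$. Frankl and Rödl [9] proved Erdős's conjecture that $m(n,t)\le(2-\varepsilon)^n$ when $\eta n\le t\le(1/2-\eta)n$, obtaining $1.99^n$ for $t=\lfloor n/4\rfloor$.

Our main result is that the better of the two obvious constructions always has the correct growth rate.

**Theorem 1.1.** *For $0\le t\le n/2$,*
$$m(n,t)=2^{o(n)}\max\left\{\binom nt,\ \binom n{\lfloor (n+t)/2\rfloor}\right\}.$$
*In particular, $m(n,\lfloor n/4\rfloor)=(1.9378\ldots+o(1))^n$.*

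For $t>n/2$ the first construction already has size at least $2^{n-1}$.

Next let $Q_n(D)$ be the graph on $\{0,1\}^n$ joining points at Hamming distance exactly $D$. After rescaling, it is a unit-distance graph in $\mathbb R^n$. It is bipartite for odd $D$. For even $D$, a Hamming ball of radius $D/2-1$ is independent.

The graph $Q_n(n/2)$ is the orthogonality graph of $\{\pm1\}^n$. Frankl [7] found its independence number when $n/4$ is a power of an odd prime, and conjectured the same formula whenever $4\mid n$. Ihringer and Tanaka [12] proved the formula for powers of two. The spherical analogue, the double-cap conjecture, is the subject of the recent work [11].

**Theorem 1.2.** *For even $D$ with $3n/7\le D\le n$,*
$$\alpha(Q_n(D))=2^{(H(D/2n)+o(1))n}\qquad\text{and}\qquad\chi(Q_n(D))=2^{(1-H(D/2n)+o(1))n}.$$

Thus, for all $n$ divisible by four, the orthogonality graph has independence number $(1.7547\ldots+o(1))^n$ and chromatic number $(1.1397\ldots+o(1))^n$.

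Finally, let $m(n,k,t)$ be defined like $m(n,t)$, but for families of $k$-element sets. Frankl and Wilson proved that $m(n,k,t)\le\binom n{k-t-1}$ when $k\ge2t+1$ and $k-t$ is a prime power. This does not determine $m(n,t)$ even for special $n$ and $t$, because a family is free to choose its value of $k$.

For general $k-t$, Keevash and Long [13] deduced the Frankl–Rödl theorem from the Frankl–Wilson theorem. Kupavskii, Sagdeev and Zakharov [14] gave a reduction that loses a factor of three or four in the exponent. Exact results are known in several ranges where $t$ is much smaller than $n$ [5, 15]. See [2] for a recent account of the prime-power obstacle.

**Theorem 1.3.** *If $\max\{0,2k-n\}\le t\le k^2/n$ and $t<k$, then*
$$m(n,k,t)=2^{o(n)}\binom n{k-t}.$$

These results do not improve the bounds on $\chi(\mathbb R^d)$, and they do not give exact values. We also do not know the full ranges of Theorems 1.2 and 1.3. Some lower bound on $D$ is needed, because for small $D/n$ a union of well-separated balls is exponentially larger than a single ball. We expect the following.

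**Conjecture 1.4.** *Theorem 1.2 holds for all even $D\ge n/3$, and Theorem 1.3 holds for all $t\le k/2$.*

All three theorems follow from Theorem 4.1. It says that the distances from a typical member $y$ of a family to the other members include every even integer in an explicit interval. To prove it, we cut the coordinates into short random blocks, expose one random member from left to right, and expose $y$ from right to left. Within a typical block both conditional laws are close to product measures. The later blocks may depend on this block in an arbitrary way, but they affect the available distances only through two integers, which we fix by the pigeonhole principle.

The idea of exposing two vectors in opposite directions comes from Rao and Yehudayoff [20], who used it to prove anticoncentration and smoothness of inner products. Their work is related to Sgall's bound [21] on the number of distinct intersection sizes between two families. The approximation by product measures is a form of the pinning argument of Montanari [18] and Raghavendra and Tan [19]. What we add is a way to obtain a complete interval of distances whose upper end matches the Hamming ball.

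Section 2 sets up the random blocks. Section 3 treats a single block, and Section 4 combines the blocks. Section 5 proves Theorems 1.2 and 1.3, and Section 6 deduces Theorem 1.1.

## 2 Preliminaries and random blocks

We identify sets with their indicator vectors. We write $x(j)$ for the $j$th coordinate of $x$, $|x|$ for its weight, and $d$ for Hamming distance. The letter $H$ also denotes Shannon entropy.

For a finite set $B$ and $a\in[0,1]^B$, let $\pi_a$ be the product measure on $\{0,1\}^B$ with mean $a$. The bounded differences inequality [17], applied to both tails of $d(\cdot,C)$, gives
$$\pi_a(C)\,\pi_a\{w:d(w,C)\ge s\}\le e^{-s^2/|B|}\tag{2.1}$$
for every nonempty $C\subseteq\{0,1\}^B$.

For $a,b\in[0,1]^B$, put
$$L(a,b)=\sum_j|a_j-b_j|,\qquad T(a,b)=\sum_j(a_j+b_j-2a_jb_j),$$
$$U(a,b)=\sum_j\min\{a_j+b_j,\,2-a_j-b_j\}.$$
Here $T$ is the expected distance between independent samples of $\pi_a$ and $\pi_b$. The numbers $L$ and $U$ are the least and greatest expected distances under a coupling, and each is attained by coupling the coordinates independently. A direct check gives
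$$U-L=2\sum_j\min\{a_j,1-a_j,b_j,1-b_j\}.\tag{2.2}$$
Writing $v_j=a_j(1-a_j)b_j(1-b_j)$, we also have
$$U-T=2\sum_j\min\{a_jb_j,(1-a_j)(1-b_j)\}\le2\sum_j\sqrt{v_j},$$
$$T-L=2\sum_j\min\{a_j(1-b_j),b_j(1-a_j)\}\ge2\sum_jv_j .$$
Hence, by Cauchy–Schwarz,
$$(U-T)^2\le2|B|(T-L).\tag{2.3}$$

We now describe the random experiment used in the rest of the paper. Let $A\subseteq\{0,1\}^n$ be nonempty, and put
$$f=\lceil n^{1/3}\rceil,\qquad q=\lceil n/f\rceil .$$
Order the coordinates uniformly at random and cut them into consecutive blocks $B_1,\dots,B_q$. Each has size $f$, except that the last may be smaller. Write $x_i$ for the restriction of $x$ to $B_i$, and define $x_{<i}$, $x_{>i}$ and $x_{\ge i}$ in the same way.

Let $X$ and $Y$ be uniform in $A$, independent of each other and of the ordering. Given the ordering, let $\mu_i$ be the conditional law of $X_i$ given $X_{<i}$, and let $\nu_i$ be the conditional law of $Y_i$ given $Y_{>i}$. For $j\in B_i$, set
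$$a_j=\mathbb P(X(j)=1\mid X_{<i}),\qquad b_j=\mathbb P(Y(j)=1\mid Y_{>i}).$$
This defines random vectors $a,b\in[0,1]^n$. For each fixed ordering they are independent and have the same mean $\mathbb EX$. From now on $L,T,U$ without arguments refer to these two vectors.

Let $\pi_i$ and $\pi_i'$ be the product measures on $\{0,1\}^{B_i}$ with the marginals of $\mu_i$ and $\nu_i$. Call the index $i$ *regular* if
$$\mu_i(X_i)\le n\,\pi_i(X_i)\qquad\text{and}\qquad\nu_i(Y_i)\le n\,\pi_i'(Y_i).$$

**Lemma 2.1.** *The expected number of indices that are not regular is $O(q/\log n)$.*

*Proof.* Let $h(s)$ be the entropy of the $s$th coordinate of $X$ given the first $s-1$, averaged over orderings. Conditioning reduces entropy, so by symmetry
$$1\ge h(1)\ge\dots\ge h(n)\ge0.$$
The relative entropy of $\mu_i$ with respect to $\pi_i$ is
$$K_i=\sum_{j\in B_i}H(a_j)-H(\mu_i).$$
If $B_i$ occupies positions $s,\dots,s'$, then
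$$\mathbb EK_i=|B_i|h(s)-\sum_{u=s}^{s'}h(u)\le f\,(h(s)-h(s')).$$
Thus $\sum_i\mathbb EK_i\le f$.

Since $\log u\le u$, the negative part of $\log(\mu_i(X_i)/\pi_i(X_i))$ has expectation at most $1$. Markov's inequality therefore gives
$$\mathbb P\big(\mu_i(X_i)>n\,\pi_i(X_i)\big)\le\frac{\mathbb EK_i+1}{\log n}.$$
Sum over $i$ and use $f=O(q)$. The argument for $Y$ is the same with the ordering reversed. ∎

**Lemma 2.2.** *We have $\sum_j\mathbb EH(a_j)\ge\log|A|$, and likewise for $b$. Moreover, with probability $1-o(1)$,*
$$H(U/2n)\ge\frac{\log|A|}{n}-o(1).$$

*Proof.* Fix the ordering. By the chain rule,
$$\log|A|=\sum_i-\log\mu_i(X_i).$$
The $i$th term has conditional mean $H(\mu_i)\le\sum_{j\in B_i}H(a_j)$ given $X_{<i}$. This proves the first assertion.

The $i$th term exceeds $f+s$ with conditional probability at most $2^{-s}$, so its conditional variance is $O(f^2)$. The differences $-\log\mu_i(X_i)-H(\mu_i)$ are martingale differences, and their sum has variance $O(qf^2)=O(n^{4/3})$. By Chebyshev's inequality, with probability $1-o(1)$,
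$$\sum_jH(a_j)\ge\log|A|-o(n).$$
The same holds for $b$.

Finally,
$$\sum_j\big(\min\{a_j,1-a_j\}+\min\{b_j,1-b_j\}\big)\le U\le n.$$
As $H$ is concave, symmetric about $1/2$, and increasing on $[0,1/2]$, this gives
$$\sum_j\big(H(a_j)+H(b_j)\big)\le2nH(U/2n).\qquad∎$$

## 3 Distances within a block

In this section we show that a set of polynomial density in a product measure has enough distances to a typical point of another product measure. The first conclusion below controls the endpoints of our interval, and the second will remove its gaps.

**Lemma 3.1.** *Fix $\gamma\in(0,1)$ and let $n$ be sufficiently large. Let $a,b\in[0,1]^f$, and let $C\subseteq\{0,1\}^f$ satisfy $\pi_a(C)\ge n^{-4}$. For all $z$ outside a set of $\pi_b$-measure at most $n^{-4}$, the set*
$$R=\{d(w,z):w\in C\}$$
*has the following properties.*

1. *It contains an element within $2f^{2/3}$ of $L(a,b)$ and an element within $2f^{2/3}$ of $U(a,b)$.*
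2. *If $U(a,b)-L(a,b)\ge\gamma f$, it contains two elements differing by exactly $2$.*

*Proof.* Couple $w\sim\pi_a$ and $z\sim\pi_b$ independently in each coordinate so that $\mathbb E\,d(w,z)=L(a,b)$. By Hoeffding's inequality,
$$|d(w,z)-L(a,b)|\le f^{2/3}$$
except with probability at most $2e^{-2f^{1/3}}$. By (2.1), $d(w,C)\le f^{2/3}$ except with probability at most $n^4e^{-f^{1/3}}$. When both inequalities hold, $R$ has an element within $2f^{2/3}$ of $L(a,b)$. The same argument applies to $U(a,b)$. Thus (1) fails with probability $o(n^{-4})$.

Now suppose that $U(a,b)-L(a,b)\ge\gamma f$, and put $\beta=\gamma/4$. By (2.2), at least $\gamma f/2$ coordinates satisfy $a_j,b_j\in[\beta,1-\beta]$. Among them choose $\lceil\log^2n\rceil$ disjoint groups, each of size $g=\lceil n^{1/4}\rceil$.

We claim that for each group $G$ there are distinct $w,w'\in C$ that have equal weight, agree outside $G$, and differ in at most $34$ coordinates.

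By Hoeffding's inequality, the members of $C$ with at least $\beta g/2$ zeros in $G$ have total measure at least $n^{-4}/2$. From each such $w$, form all vectors obtained by changing exactly $17$ zeros in $G$ to ones. There are $\Omega_\gamma(g^{17})$ of these, and each has measure at least $\beta^{17}\pi_a(w)$. Counted with multiplicity, the resulting vectors have total measure
$$\Omega_\gamma(g^{17}n^{-4})=\Omega_\gamma(n^{1/4})>1 .$$
So some vector arises from two distinct members of $C$, which proves the claim.

Fix such a pair for each group. Equality of weights gives
$$d(w,z)-d(w',z)=2\langle w'-w,z\rangle .$$
This equals $2$ if, on the coordinates where $w$ and $w'$ differ, $z$ has a single one and it lies at a coordinate where $w'$ is one. That event has probability at least $\beta^{34}$. The events for different groups are independent, so (2) fails with probability at most
$$(1-\beta^{34})^{\log^2n}=o(n^{-4}).\qquad∎$$

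## 4 Filling an interval of distances

We now return to the experiment of Section 2 and combine the blocks.

**Theorem 4.1.** *Fix $\gamma\in(0,1)$. Let $A\subseteq\{0,1\}^n$ be nonempty, with all weights of the same parity. With probability $1-o(1)$, uniformly in $A$, every even integer in*
$$[L+2\gamma n,\ U-2\gamma n]$$
*equals $d(x,Y)$ for some $x\in A$.*

*Proof.* Fix the ordering for the moment. For $x,y\in A$ and $1\le i\le q+1$, put
$$S_i(x,y)=\{d(x'_{\ge i},y_{\ge i}):x'\in A,\ x'_{<i}=x_{<i}\}.$$
All elements of $S_i(x,y)$ have the same parity. The set $S_1(x,y)$ consists of the distances from $y$ to $A$, which are even.

Let $L_i$ and $U_i$ be the contributions of $B_i$ to $L$ and $U$ when $(X,Y)=(x,y)$. They depend only on $(x_{<i},y_{>i})$, and $0\le L_i\le U_i\le f$. Call $i$ *wide* if $U_i-L_i\ge\gamma f$.

By a *progression* we mean a nonempty set of the form $\{u,u+2,\dots,v\}\subseteq\{0,\dots,n\}$. There are at most $(n+1)^2$ of them. By downward induction on $i$, we construct progressions
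$$P_i(x,y)\subseteq S_i(x,y)$$
that depend on $y$ only through $y_{\ge i}$.

Start with $P_{q+1}=\{0\}$. Suppose that $P_{i+1}$ has been defined for all pairs. For each progression $P$, let
$$C_P=\{x'_i:x'\in A,\ x'_{<i}=x_{<i},\ P_{i+1}(x',y)=P\}.$$
These sets depend only on $(x_{<i},y_{>i})$. Now take $P=P_{i+1}(x,y)$, so that $x_i\in C_P$, and put
$$R_i=\{d(w,y_i):w\in C_P\}.$$
For each $x'$ appearing in the definition of $C_P$, we have $P\subseteq S_{i+1}(x',y)$. Therefore
$$R_i+P\subseteq S_i(x,y).\tag{4.1}$$
In particular, all elements of $R_i\subseteq[0,f]$ have the same parity.

Define $P_i(x,y)$ by the first applicable rule below, taking the least possible $r$ whenever there is a choice.

- **(a)** If $|P|\ge f$, take $R_i+P$. This is a progression, since the gaps in $R_i$ are even and at most $f$.
- **(b)** If $i$ is wide and $R_i$ contains a pair $r,r+2$, take $\{r,r+2\}+P$.
- **(c)** Otherwise take $r+P$, where $r\in R_i$ is closest to $L_i$.

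By (4.1), this completes the construction. The number of terms never decreases as $i$ decreases, and it increases whenever (b) is used. Hence, for each pair $(x,y)$, rule (b) is used at most $f$ times.

Now take $(x,y)=(X,Y)$. Call $i$ *successful* if $|B_i|=f$ and $R_i$ satisfies both conclusions of Lemma 3.1 for the marginals on $B_i$. We show that almost all indices are successful.

Suppose that $|B_i|=f$, and condition on the ordering and on $(X_{<i},Y_{>i})$. This fixes all the sets $C_P$, while $X_i\sim\mu_i$ and $Y_i\sim\nu_i$. If $i$ is regular but not successful, then one of the following holds for some progression $P$:

- $\pi_i(C_P)<n^{-4}$ and $X_i\in C_P$;
- $\pi_i(C_P)\ge n^{-4}$ and $Y_i$ lies in the exceptional set that Lemma 3.1 assigns to $C_P$.

For a given $P$, each of these events occurs together with regularity with probability at most $n\cdot n^{-4}$. So $i$ is regular but not successful with probability at most $2(n+1)^2n^{-3}$. By Lemma 2.1 and Markov's inequality, with probability $1-o(1)$ only $o(q)$ indices are not successful.

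Consider a successful index at which (a) or (c) is used. If (c) is used, the index is not wide, by conclusion (2) of Lemma 3.1. In either case, conclusion (1) gives
$$\min P_i\le\min P_{i+1}+L_i+2f^{2/3},$$
$$\max P_i\ge\max P_{i+1}+U_i-\gamma f-2f^{2/3}.$$
At each of the remaining $o(q)+f$ indices we still have
$$\min P_i\le\min P_{i+1}+L_i+f,\qquad\max P_i\ge\max P_{i+1}+U_i-f.$$
Since $qf=(1+o(1))n$ and $f^2=o(n)$, summing gives
$$\min P_1\le L+o(n),\qquad\max P_1\ge U-\gamma n-o(n).$$
The progression $P_1$ consists of distances from $Y$ to $A$, and so the theorem follows. ∎

## 5 Forbidden distances in the cube and in a layer

In this section we prove Theorems 1.2 and 1.3. Both upper bounds use the following consequence of Theorem 4.1.

**Lemma 5.1.** *Fix $\varepsilon>0$ and let $n$ be sufficiently large. Let $D=2pn$ be an even integer with $0<p\le1/2$. Suppose that $A\subseteq\{0,1\}^n$ has all weights of the same parity and*
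$$|A|\ge2^{(H(p)+\varepsilon)n}.$$
*Then $A$ contains two points at distance $D$ in each of the following cases.*

1. *$p\ge3/14$.*
2. *Every member of $A$ has weight $k$, and $pn\ge k(n-k)/n$.*

*Proof.* By Lemma 2.2 and uniform continuity of $H$, there is $\delta=\delta(\varepsilon)\in(0,1)$ such that, with probability $1-o(1)$,
$$U\ge D+\delta n.\tag{5.1}$$
It suffices to find $\eta=\eta(\varepsilon)>0$ such that $L\le D-\eta n$ with probability bounded below in terms of $\varepsilon$. Indeed, this event then occurs together with (5.1) and the conclusion of Theorem 4.1 for $\gamma=\min\{\delta,\eta\}/2$.

In case (1), recall that for each ordering $a_j$ and $b_j$ are independent with equal means. Together with Pinsker's inequality $(u-\tfrac12)^2\le\frac{\ln2}2(1-H(u))$, this gives
$$\mathbb E(a_j-b_j)^2\le\mathbb E(a_j-\tfrac12)^2+\mathbb E(b_j-\tfrac12)^2\le\frac{\ln2}2\big(2-\mathbb EH(a_j)-\mathbb EH(b_j)\big).$$
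By Cauchy–Schwarz and Lemma 2.2,
$$(\mathbb EL)^2\le n^2\,(1-H(p)-\varepsilon)\ln2 .$$
On $[3/14,1/2]$ we have $(1-H(p))\ln2\le4p^2$: the left side decreases, the right side increases, and at $p=3/14$ they equal $0.1735\ldots$ and $0.1836\ldots$. Hence
$$(\mathbb EL)^2\le D^2-\varepsilon n^2\ln2,$$
and so $\mathbb EL\le D-\varepsilon n/3$. By Markov's inequality, $L\le D-\varepsilon n/6$ with probability at least $\varepsilon/6$.

In case (2), put $m_j=\mathbb P(X(j)=1)$, so that $\sum_jm_j=k$. By independence and concavity,
$$\mathbb ET=\sum_j2m_j(1-m_j)\le\frac{2k(n-k)}n\le D .$$
Put $\eta=\delta^2/16$. By Markov's inequality, $T\le D+\eta n$ with probability at least $\eta/2$. When (5.1) also holds, we have $U-T\ge\delta n/2$. Then (2.3) gives
$$T-L\ge\delta^2n/8=2\eta n,$$
and therefore $L\le D-\eta n$. ∎

*Proof of Theorem 1.2.* At least half of the points of any independent set have weights of the same parity. Lemma 5.1(1) thus gives the upper bound on $\alpha(Q_n(D))$. A Hamming ball of radius $D/2-1$ gives the matching lower bound.

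The graph is vertex-transitive, so its fractional chromatic number is $2^n/\alpha$. By Lovász's bound on the ratio of integral to fractional covers [16],
$$\frac{2^n}{\alpha}\le\chi(Q_n(D))\le(1+\ln\alpha)\frac{2^n}{\alpha}.$$
This gives the formula for the chromatic number. ∎

*Proof of Theorem 1.3.* Put $r=k-t$ and $p=r/n$. Two $k$-sets meet in $t$ elements exactly when their distance is $2r$. The hypotheses say that $r>0$ and
$$\frac{k(n-k)}n\le r\le\min\{k,n-k\}.$$
Since $\binom nr=2^{H(p)n+o(n)}$, the upper bound follows from Lemma 5.1(2).

The lower bound is the standard construction of Ahlswede and Khachatrian [1]; see [3]. Choose $c\in[0,1]$ with
$$c(1-p)+(1-c)p=k/n,$$
and take all $k$-sets within distance $r-1$ of a fixed set of size $cn+O(1)$. Any two of them meet in more than $t$ elements. Counting those obtained by changing $pcn+O(1)$ coordinates inside the fixed set and $p(1-c)n+O(1)$ outside it gives $2^{H(p)n-o(n)}$ sets. ∎

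## 6 Erdős's problem

It remains to combine the two preceding theorems. Theorem 1.3 handles the layers with $k\ge\sqrt{tn}$. For the other layers, we apply Theorem 1.2 inside a smaller cube.

*Proof of Theorem 1.1.* The lower bound follows from the two constructions in the introduction. Put
$$\tau=t/n,\qquad\kappa_0=\max\{\tau,(1-\tau)/2\}\in[1/3,1/2].$$
The maximum in the theorem is $2^{H(\kappa_0)n+o(n)}$. There are only $n+1$ layers, so it suffices to prove that
$$\frac1n\log m(n,k,t)\le H(\kappa_0)+o(1)\qquad\text{for every }k.\tag{6.1}$$

Write $\kappa=k/n$ and $\mu=\min\{\kappa,1-\kappa\}$. If $\mu\le\kappa_0$, then (6.1) follows from the size of the layer. So assume that $\mu>\kappa_0$, and put $r=k-t$ and $p=r/n$. Since $\tau\le\kappa_0<\kappa<1-\kappa_0\le(1+\tau)/2$, we have
$$0<p<\frac{1-\tau}2\le\kappa_0<\mu .$$
If $\tau\le\kappa^2$, then Theorem 1.3 bounds the left side of (6.1) by $H(p)+o(1)$, which is enough. We may therefore also assume that $\tau>\kappa^2$, or equivalently
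$$p<\mu(1-\mu).\tag{6.2}$$

Put $k'=\min\{\lfloor7r/3\rfloor,\mu n\}$, so that $r\le k'\le7r/3$. Choose uniformly at random disjoint sets $I,O\subseteq[n]$ of sizes $k-k'$ and $n-k-k'$. The $k$-sets containing $I$ and missing $O$ form an isometric copy of the middle layer of $\{0,1\}^{2k'}$. Every $k$-set is equally likely to lie in this copy.

Applying Theorem 1.2 in dimension $2k'$ with distance $2r$, and averaging, gives
$$\frac1n\log m(n,k,t)\le H(\mu)-\lambda+o(1),\qquad\text{where }\lambda=\frac{2k'}n\Big(1-H\Big(\frac r{2k'}\Big)\Big).$$
It remains to check that $\lambda\ge H(\mu)-H(\kappa_0)-o(1)$.

Suppose first that $k'=\lfloor7r/3\rfloor$. Since $\frac{14}3(1-H(3/14))=1.168\ldots$, we have $\lambda\ge p-o(1)$. On the other hand, $H'\le1$ on $[1/3,1)$, so
$$H(\mu)-H(\kappa_0)=H(\kappa)-H(\kappa_0)\le\kappa-\kappa_0\le p .$$

Suppose instead that $k'=\mu n$. By (6.2),
$$\lambda\ge2\mu\Big(1-H\Big(\frac{1-\mu}2\Big)\Big),$$
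and the right side increases with $\mu$. If $1/3<\mu\le2/5$, then
$$\lambda>0.054>H(2/5)-H(1/3)\ge H(\mu)-H(\kappa_0).$$
If $\mu>2/5$, then
$$\lambda>0.094>1-H(1/3)\ge H(\mu)-H(\kappa_0).$$
This proves (6.1), and hence the theorem. ∎
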